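\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Conjecture}[Thm]{Conjecture}

\begin{document}

\title{Near-optimal solutions in combinatorial optimization: Bipartite matching and the continuum random tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the scaling limit of the best solutions to the $n$ by $n$ random assignment problem. The second best assignment, the third best and so on exceed the optimum in cost by order $n^{-3/2}$, and differ from it in order $\sqrt n$ edges. After rescaling, these costs and distances converge jointly to a point process built on the Brownian continuum random tree, with an explicit intensity. Further from the optimum, we show that there are $\exp(\Theta(n\epsilon^{2/3}))$ assignments within $\epsilon$ of the minimum cost, throughout the range $n^{-3/2}\ll\epsilon\le 1$.
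\end{abstract}

\section{Introduction}\label{S:intro}

In an optimization problem with random edge costs, the optimum is the smallest of a huge number of strongly dependent random variables. The first question is how it is distributed. The next is what lies just above it: how close its competitors are in cost, how different they look, and how many they are. This decides how sensitive the optimum is to errors in the data, and in statistical physics it governs the behavior at low temperature. Here we treat these questions for bipartite matching.

\subsection{Minimum cost matching}

Take an $n$ by $n$ matrix of independent mean 1 exponential costs. An \emph{assignment} selects one entry in each row and each column, and $C_n$ is the smallest total cost of an assignment.

The distribution of $C_n$ is by now well understood. The limit $\pi^2/6$ was predicted by Marc M\'ezard and Giorgio Parisi \cite{MP85} and established by David Aldous \cite{A01}. The exact mean $1+1/4+\dots+1/n^2$ was proved in \cite{LW04,NPS05}. Johan W\"astlund \cite{W26} gave a recursion for the moment generating function, and conjectured a zero-free disk that would imply a Gaussian limit. The Gaussian limit was then proved by Gilles Mordant \cite{M26} with a different method.

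\subsection{The competitors}

List the costs of all $n!$ assignments as
\[ C_n=C_n^{(0)}<C_n^{(1)}<C_n^{(2)}<\cdots, \]
and let $d_n^{(i)}$ be the number of rows in which the $i$th assignment differs from the optimal one.

Much less is known about this list. Aldous \cite{A01} showed that an assignment differing from the optimum in a fixed fraction $\delta$ of the rows has an excess cost bounded away from zero. For matching and related problems, Aldous and Allon Percus \cite{AP03} predicted an excess of order $\delta^3$. At the very bottom of the list, simulations of non-bipartite matching by J\'er\^ome Houdayer and Olivier Martin \cite{HM98} indicate that the closest competitors differ from the optimum in about $\sqrt n$ edges. For costs uniform on $[0,1]$, Alan Frieze and Gregory Sorkin \cite{FS07} state that the expected gap $C_n^{(1)}-C_n$ is at least of order $1/n^2$ and at most of order $(\log n)/n^2$.

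\subsection{Results}

\begin{Thm}\label{T:limit}
Let the costs be independent, and either mean 1 exponential or uniform on $[0,1]$. For every fixed $k$, as $n\to\infty$,
\[
\left(\frac{n^{3/2}\,(C_n^{(i)}-C_n)}{\sqrt3},\ \frac{2\,d_n^{(i)}}{\sqrt{3n}}\right)_{i=1}^k\ \overset{\mathcal D}{\longrightarrow}\ (\xi_i,t_i)_{i=1}^k .
\]
Here $0<\xi_1<\xi_2<\cdots$ and $t_1,t_2,\ldots>0$ are the energies and lengths of the excitations of the continuum random tree, defined in Section~\ref{S:object}. The points $(\xi_i,t_i)$ have intensity
\begin{equation}\label{intensity}
e^{-t^2/2}\sum_{j\ge0}\frac{(\xi t)^j}{j!^2}\;d\xi\,dt .
\end{equation}
\end{Thm}

In particular the gap between the two best assignments is of order $n^{-3/2}$. By Fatou's lemma its expectation is at least of this order, so the upper bound stated in \cite{FS07} cannot hold. The smallest positive reduced cost of an edge is indeed of order $n^{-2}$, but we will see that such an edge is almost never part of a cheap assignment.

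Our second theorem covers the rest of the list, up to an excess cost of order 1. We say that an event holds \emph{with high probability} if its probability tends to 1 as $n\to\infty$.

\begin{Thm}\label{T:count}
For exponential costs, let $N(\epsilon)$ be the number of assignments of cost at most $C_n+\epsilon$. There are absolute constants $c_1,c_2>0$ such that if $\epsilon=\epsilon_n\le1$ and $n^{3/2}\epsilon\to\infty$, then with high probability
\[ c_1\,n\,\epsilon^{2/3}\le\log N(\epsilon)\le c_2\,n\,\epsilon^{2/3}. \]
\end{Thm}

Together the theorems say that the $k$th best assignment has excess cost of order $((\log k)/n)^{3/2}$, for all $k$ from 2 up to exponentially large.

The proofs start from the exact finite $n$ law of a dual solution and its tree of tight edges. The change of variables leading to this law, and the product law we compare it with, are due to Mordant \cite{M26}, who works with uniform costs. Independent exponential gaps of the same kind occur already in \cite{NPS05}. Mordant sums over the tree in order to study the optimal cost. We keep the tree, determine its geometry, and read off the competitors from it.

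\section{The limit and its consequences}\label{S:object}

In this section we describe the limit in Theorem~\ref{T:limit} and compute its intensity. The proof of convergence is in Section~\ref{S:proof}.

\subsection{The continuum random tree}

Let $\mathcal T$ be the Brownian continuum random tree of Aldous \cite{A91,A93}. It is a rooted real tree with a length measure and a probability measure $\mu$, and every subtree of descendants with more than one point has positive $\mu$-measure.

We use the following description. Sample $b_1,\dots,b_m$ independently from $\mu$. The $i$th \emph{branch} is the path from $b_i$ towards the root, stopped at the root or at the first point of an earlier branch. The lengths $\ell_1,\dots,\ell_m$ of the branches and the endpoints of branches $2,\dots,m$ have joint density
\begin{equation}\label{crt}
L\,e^{-L^2/2},\qquad L=\ell_1+\dots+\ell_m .
\end{equation}
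The density is with respect to Lebesgue measure for the lengths, and length measure on the earlier branches for the endpoints.

\subsection{Jumps and excitations}

Given $\mathcal T$, take a Poisson process of triples $(a,b,\xi)\in\mathcal T\times\mathcal T\times(0,\infty)$ with intensity $\operatorname{length}(da)\,\mu(db)\,d\xi$. We call such a triple a \emph{jump} with source $a$, target $b$ and energy $\xi$.

An \emph{excitation} is a finite nonempty set of jumps with the following property. From each target we can walk towards the root until we first meet one of the sources in the set, and the paths so obtained are pairwise disjoint. The paths and jumps then form a collection of disjoint cycles. The \emph{energy} of the excitation is the sum of the energies of its jumps, and its \emph{length} is the total length of its paths.

\subsection{The intensity}\label{S:intensity}

Suppose that we walk distances $s_1,\dots,s_j$ towards the root from $j$ independent points of law $\mu$. We verify at the end of Section~\ref{S:subtree} that
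\begin{equation}\label{disjoint}
\mathbb P(\text{the $j$ paths are disjoint and avoid the root})=e^{-(s_1+\dots+s_j)^2/2}.
\end{equation}

We can now count excitations with $j$ jumps by the Mecke formula for Poisson processes. Ordering the jumps gives a factor $1/j!$, which cancels against the $j!$ ways of pairing targets with sources. Integrating a source along the path from its paired target gives Lebesgue measure $ds_i$. The simplices of energies summing to $\xi$ and of lengths summing to $t$ therefore give the intensity
\[ \frac{\xi^{j-1}}{(j-1)!}\cdot\frac{t^{j-1}}{(j-1)!}\cdot e^{-t^2/2}. \]
Summing over $j\ge1$ proves \eqref{intensity}.

It follows that only finitely many excitations have energy below a given bound. Their energies are distinct, since different excitations have different sets of jumps. There are infinitely many in all, because given $\mathcal T$, the energies of the one-jump excitations form a Poisson process whose rate is the $\mu$-average distance to the root. Hence the sequence $(\xi_i,t_i)$ is well defined.

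This rate has mean $\sqrt{\pi/2}$. Comparing with \eqref{intensity}, we find that $\mathbb P(\xi_1\le\xi)\sim\sqrt{\pi/2}\cdot\xi$ as $\xi\to0$.

\section{The dual solution}\label{S:dual}

Until Section~\ref{S:uniform} the costs are exponential. From now on we multiply them by $n$, so that the entries $x_{ab}$ have mean $n$. The letters $c$ and $C$ denote positive absolute constants that may change from line to line.

\subsection{Potentials and the tree}

Relabel the columns so that the optimal assignment is the identity, and regard row $a$ and column $a$ as a single vertex. For $a\ne b$, give the arc $a\to b$ the length $x_{ab}-x_{aa}$. By optimality every directed cycle has positive length.

Choose a root $r$ uniformly at random, and let $p_a$ be the length of the shortest path from $a$ to $r$. Put
\[ u_a=x_{aa}+p_a,\qquad w(a,b)=x_{ab}+p_b-u_a\ge0 . \]
Almost surely each $a\ne r$ has exactly one arc $a\to\phi(a)$ with $w=0$, and $r$ has none. These arcs form a tree directed towards $r$. We set $\phi(r)=r$, and call all other arcs \emph{jumps}.

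An assignment is a permutation $\tau$ of the vertices. Its \emph{excess} over the optimum is the sum of $w(a,\tau(a))$ over the vertices that it moves. Every nontrivial cycle of $\tau$ contains a jump. Thus $\tau$ consists of disjoint paths of the tree, linked into cycles by jumps.

\subsection{The exact law}

For a vector $p$, let
\[ \Lambda(u)=\frac1n\sum_b\max(u-p_b,0). \]
We define a \emph{reference law} for $(p,u,\phi,w)$ in three steps. The potentials $p$ and $u$ matter only up to a common translation.
\begin{enumerate}
\item The vector $p$ has density proportional to $\exp(-\sum_a\Lambda(p_a))$.
\item Given $p$, the pairs $(u_a,\phi(a))$ are independent. The density at $(u,b)$ is $n^{-1}e^{\Lambda(p_a)-\Lambda(u)}$ for $u\ge\max(p_a,p_b)$, and zero otherwise.
\item For $b\notin\{a,\phi(a)\}$ we set $w(a,b)=\max(p_b-u_a,0)+e_{ab}$. The $e_{ab}$ are independent exponentials of mean $n$, independent of $(p,u,\phi)$.
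\end{enumerate}
Summing the density in step 2 over $b$ gives $\Lambda'(u)e^{\Lambda(p_a)-\Lambda(u)}$. So it has total mass 1, and $\Lambda(u_a)-\Lambda(p_a)$ is a mean 1 exponential.

If $g_i$ is the gap between the $i$th and $(i+1)$st smallest potentials, then $\sum_a\Lambda(p_a)=\sum_i i(n-i)g_i/n$. Hence the gaps are independent exponentials with means $n/(i(n-i))$.

\begin{Prop}\label{P:law}
The actual law of $(p,u,\phi,w)$ is the reference law conditioned on the event that $\phi$ has exactly one cycle and that this cycle is a fixed point. The event has reference probability $1/n$.
\end{Prop}

\begin{proof}
Fix $r$, so that $p_r=0$, and fix a tree $\phi$ rooted at $r$. The $2n-1$ entries $x_{aa}$ and $x_{a,\phi(a)}$ form a spanning tree of the bipartite graph of rows and columns. They are therefore related to $(p,u)$ by a linear map of determinant $\pm1$, and they are nonnegative exactly when $u_a\ge\max(p_a,p_{\phi(a)})$ for all $a$.

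Given these entries, the identity is optimal with shortest path tree $\phi$ exactly when all other entries satisfy $x_{ab}>u_a-p_b$. Such an inequality has probability $\exp(-\max(u_a-p_b,0)/n)$. By lack of memory, conditioning on it gives $w(a,b)$ the law in step 3. Including a factor $n!$ for the relabeling of columns, $(p,u,\phi)$ has density
\[ n!\;n^{-(2n-1)}\prod_ae^{-\Lambda(u_a)} . \]
The normalizing constant in step 1 is $n!\,n^{n-1}/(n-1)!^2$, so the reference density at the same point is
\[ \frac{(n-1)!^2}{n!\,n^{n-1}}\;n^{-n}\prod_ae^{-\Lambda(u_a)} . \]
The ratio is $n^2$. Averaging over the $n$ roots proves the proposition.
\end{proof}

\subsection{A Markov chain}\label{S:chain}

Let $U_a=e^{-\Lambda(p_a)}$ and $V_a=e^{-\Lambda(u_a)}$. Across the $i$th gap, $\Lambda$ increases by an exponential of mean $1/(n-i)$. Under the reference law, one of the $U_a$ is therefore 1, and the others are distributed as $n-1$ independent uniform points of $[0,1]$. Moreover, $V_a$ is $U_a$ times an independent uniform variable. Notice that $p_b\le u_a$ if and only if $V_a\le U_b$.

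We call $p$ \emph{regular} if
\begin{itemize}
\item $\max p-\min p\le\log^2n-1$, and
\item the empirical distribution function of the $U_a$ is everywhere within $n^{-1/4}$ of the uniform one.
\end{itemize}
The range of $p$ is a sum of independent exponentials with means at most 2 and total mean $O(\log n)$. By exponential tail bounds, regularity fails with reference probability $o(1/n)$. By Proposition~\ref{P:law}, $p$ is regular with high probability in the actual model.

Given $p$, the reference probability that $\phi(a)=b$ is
\[ P(a,b)=\frac1{nU_a}\int_{\max(p_a,p_b)}^\infty e^{-\Lambda(u)}\,du . \]
This is the transition matrix of a reversible Markov chain, whose stationary distribution is $q_a=U_a/\sum_bU_b$.

Let $H=\{b:U_b\ge1/2\}$, and call $a$ \emph{open} if $u_a\ge p_b$ for all $b\in H$. Put
\[ \sigma=\frac2{\sqrt{3n}} . \]
We have $\Lambda'\le1$ everywhere, and $\Lambda'=1$ above the largest potential. For regular $p$ and large $n$ it follows that $|H|\sim n/2$ and
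\begin{gather}
P(a,b)\le\frac{\log^2n}n,\qquad P(a,a)\ge\frac1n, \label{upper}\\
\mathbb P(\phi(a)=b\text{ and $a$ is open}\mid p)\ge\frac1{2n}\quad\text{for }b\in H, \label{doeblin}\\
q_b\le\frac3n,\qquad q_b\ge\frac1{2n}\ \text{ for }b\in H,\qquad\sum_bq_b^2\sim\sigma^2 . \label{stationary}
\end{gather}

By \eqref{doeblin}, the chain can be run so that each step, independently with probability $1/5$, is a fresh uniform sample from $H$. After $\log^2n$ steps it is therefore stationary, up to an error smaller than any power of $n$. Similarly, the average of a bounded function of $(a,u_a)$ over $\delta\sqrt n$ consecutive steps is within $o(1)$ of its stationary mean, except with probability smaller than any power of $n$.

In the stationary state, $U_a$ has asymptotic density $2y$ on $[0,1]$. Hence $V_a$ has asymptotic distribution function
\begin{equation}\label{h}
h(y)=2y-y^2,\qquad\text{with}\qquad\int_0^1h(y)\,dy=\frac23 .
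\end{equation}

In the actual model, given $p$ and $r$, a tree has probability proportional to $\prod_{a\ne r}P(a,\phi(a))$. By the Markov chain tree theorem, the sum of these products over all trees rooted at $r$ is proportional to $q_r$. Thus, given $p$, the root has distribution proportional to $q_rP(r,r)$. By \eqref{upper}, with high probability
\[ q_r\ge\frac1{n\log^3n}. \]
We call $(p,r)$ regular if $p$ is regular and this inequality holds.

\subsection{The probability of a small forest}

Conditioning on an event of probability $1/n$ could change everything. The next lemma shows that its effect on a small part of the tree is simple. The determinant in the proof is a directed form of the transfer current formula of Burton and Pemantle \cite{BP93}.

\begin{Lemma}\label{L:forest}
Let $(p,r)$ be regular. Let $F$ be a set of at most $n^{2/3}$ vertices other than $r$, and let $\psi$ be a map from $F$ to the vertices that has no cycles or fixed points. Let $A$ consist of $r$ and the vertices that $\psi$ eventually takes to $r$. Then
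\[ \mathbb P(\phi=\psi\text{ on }F\mid p,r)=\rho\prod_{a\in F}P(a,\psi(a)), \]
where $\rho=1+o(1)$ if $A=\{r\}$, and in general
\[ q_r\,\rho=(1+o(1))\,q(A)+O(|A|\,n^{-5/4}). \]
The error terms are uniform.
\end{Lemma}

\begin{proof}
Index all matrices by the vertices other than $r$. Let $G=(I-P)^{-1}$, and put $G(r,b)=0$. Let $P^\psi$ be $P$ with each row $a\in F$ replaced by the unit mass at $\psi(a)$. By the matrix-tree theorem,
\[ \rho=\det\big((I-P^\psi)G\big)=\det\big(G(a,b)-G(\psi(a),b)\big)_{a,b\in F}. \]
Add to each row the rows of its successors in $F$. This does not change the determinant, and it replaces $\psi(a)$ by the first successor of $a$ outside $F$.

To estimate $G$, fix $b\ne r$ and define $f(a)=\sum_{y\ne r}P(a,y)G(y,b)$ for every vertex $a$. For $a\ne r$ we have $G(a,b)=\delta_{ab}+f(a)$, and therefore
\[ f(a)=P(a,b)-P(a,r)f(r)+\sum_yP(a,y)f(y). \]
Averaging with respect to $q$ gives $f(r)=q_b/q_r\le3\log^3n$. By \eqref{doeblin}, the last sum has oscillation at most $4/5$ of that of $f$. By \eqref{upper}, the oscillation of $f$ is then $O(n^{-1}\log^5n)$. Hence for $a\ne r$,
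\[ G(a,b)=\delta_{ab}+q_b/q_r+O(n^{-1}\log^5n). \]

The matrix whose determinant is $\rho$ can now be written $I+E+\mathbf 1_Aq^T/q_r$. Here the vectors are restricted to $F$, and $E$ has entries $O(n^{-1}\log^5n)$. Consequently
\[ q_r\,\rho=\det(I+E)\,\big(q_r+q^T(I+E)^{-1}\mathbf 1_A\big). \]
Since $|F|\le n^{2/3}$, we have $\det(I+E)=1+o(1)$, and the entries of $(I+E)^{-1}-I$ are $O(n^{-1}\log^5n)$. Finally $q(F)\le3n^{-1/3}$, and both claims follow.
\end{proof}

\section{Proof of the scaling limit}\label{S:proof}

The proof has two ingredients. A first moment bound shows that cheap assignments can be found by exploring a bounded number of paths of the tree. A local limit calculation shows that these paths look like paths in $\mathcal T$.

\subsection{A first moment bound}

For $z>0$ and $1\le j\le s$, let
\[ B(s,j)=C\binom{s-1}{j-1}\frac{z^j}{j!}\,e^{-cs^2/n}. \]
Notice that
\begin{equation}\label{sumB}
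\sum_jB(s,j)\le Cz\exp\big(2\sqrt{zs}-cs^2/n\big).
\end{equation}

\begin{Lemma}\label{L:moment}
Consider the assignments of excess at most $z$ that move $s$ vertices and have $j$ jumps.
\begin{enumerate}
\item Their expected number, counted only on the event that $p$ is regular, is at most $nB(s,j)$.
\item Given regular $(p,r)$, and for $s\le n^{2/3}$, the expected number of them that fix $r$ is at most $B(s,j)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Such an assignment consists of $j$ disjoint paths of $\phi$ and a pairing of their ends with their beginnings. There are at most $j!$ pairings, which cancels the factor $1/j!$ for ordering the paths. The numbers of vertices of the paths can be chosen in $\binom{s-1}{j-1}$ ways.

Since $w(a,b)\ge e_{ab}$, the jumps have total weight at most $z$ with probability at most $z^j/(j!\,n^j)$. The factor $n^{-j}$ turns the sum over starting vertices into an average.

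Under the reference law, what remains is the probability that $j$ independent runs of the chain, from uniform starting points, visit $s$ distinct vertices. A binomial$(s,1/5)$ number of these vertices are independent uniform samples from $H$. So this probability is at most $Ce^{-cs^2/n}$.

Part 1 now follows from Proposition~\ref{P:law}. Part 2 follows from the case $A=\{r\}$ of Lemma~\ref{L:forest}.
\end{proof}

\subsection{The subtree spanned by a few vertices}\label{S:subtree}

Given starting vertices $v_1,\dots,v_m$, define branches in the tree $\phi$ as we did in $\mathcal T$, and give every arc the length $\sigma$. We call a stretch $S$ of consecutive vertices \emph{typical} if
\begin{itemize}
\item $q(S)\sim\sigma^2|S|$,
\item a fraction $3/4+o(1)$ of its vertices lie in $H$, and
\item for every $y$, a fraction $h(y)+o(1)$ of its vertices have $V_a\le y$.
\end{itemize}

\begin{Lemma}\label{L:subtree}
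Condition on any sequence of regular pairs $(p,r)$, and let $v_1,\dots,v_m$ be any distinct vertices other than $r$, not depending on $\phi$ or $u$. The lengths and endpoints of the branches converge in distribution to the law \eqref{crt}. For every $\delta>0$, with high probability every stretch of at least $\delta\sqrt n$ vertices on a branch is typical.
\end{Lemma}

\begin{proof}
Prescribe that the $i$th branch has $n_i$ arcs, where $\sigma n_i\to\ell_i>0$. For $i\ge2$, prescribe also that it ends in a given stretch $S_i$ in the interior of an earlier branch, where $\sigma|S_i|\to s_i>0$.

Run the chain independently from each $v_i$ until it has made $n_i$ visits, and let $y_i$ be the last vertex of this run. Let $\mathcal D$ be the event that all visited vertices are distinct and different from $r$. By Lemma~\ref{L:forest}, the prescribed event has probability
\begin{equation}\label{local}
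\mathbb E\Big[\mathbf 1_{\mathcal D}\cdot\rho\cdot P(y_1,r)\prod_{i\ge2}P(y_i,S_i)\Big].
\end{equation}

By Section~\ref{S:chain}, all long stretches of the runs are typical, except with probability smaller than any power of $n$. We may therefore replace $q_r\rho$ by $\sigma L$, and $q(S_i)$ by $\sigma s_i$, up to factors $1+o(1)$.

The ratios $P(y_1,r)/q_r$ and $P(y_i,S_i)/q(S_i)$ are at most $\log^5n$. Condition on all but the last $\log^2n$ steps of each run. These last steps violate $\mathcal D$ with probability $O(n^{-1/3})$. They also make the $y_i$ independent with law $q$, up to a negligible error. Since $qP=q$, the product of the ratios averages to $1+o(1)$.

It remains to find $\mathbb P(\mathcal D)$. By \eqref{upper} the runs avoid $r$ with high probability. We claim that the number of pairs of visits to the same vertex is asymptotically Poisson with mean $L^2/2$.

In the $k$th factorial moment, consider first the choices of $k$ pairs whose $2k$ times are at least $\log^2n$ steps from each other and from the beginnings of the runs. The vertices at these times are essentially independent with law $q$. By \eqref{stationary} these choices contribute $(L^2/2)^k+o(1)$. By \eqref{upper}, every repeated visit has conditional probability at most $n^{-1}\log^2n$. The remaining choices therefore contribute at most $n^{-1/2}$ times a power of $\log n$. This proves the claim, and so
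\begin{equation}\label{birthday}
\mathbb P(\mathcal D)\to e^{-L^2/2}.
\end{equation}

Thus \eqref{local} is asymptotic to $\sigma^mLe^{-L^2/2}s_2\cdots s_m$. The possible lengths are spaced $\sigma$ apart, so this is the local form of \eqref{crt}. The density \eqref{crt} has total mass 1, and convergence in distribution follows.

Given $\phi$, the $u_a$ have the same conditional law as under the reference law. We may thus insert into \eqref{local} the indicator that some long stretch is not typical. The result is smaller than any power of $n$, and summing over the lengths proves the last claim.
\end{proof}

We can now verify \eqref{disjoint}. By the case $A=\{r\}$ of Lemma~\ref{L:forest} and by \eqref{birthday}, the corresponding event in the tree $\phi$ has probability tending to the right-hand side of \eqref{disjoint}. By Lemma~\ref{L:subtree}, its probability also tends to the left-hand side.

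The case $m=1$ is worth stating separately.

\begin{Prop}
Delete a fixed row and a fixed column of the cost matrix, and let $D_n$ be the number of remaining rows whose optimal column changes. Then $2D_n/\sqrt{3n}$ converges in distribution to the law with density $te^{-t^2/2}$.
\end{Prop}

\begin{proof}
By symmetry we may delete row $r$ and an independent uniform column $v$. The new optimum differs from the old one along the shortest path from $v$ to $r$, and this is a branch of $\phi$.
\end{proof}

\subsection{Concluding the proof}

Fix $K>0$ and put $z=\sqrt3K/\sqrt n$. Condition on a regular pair $(p,r)$. Call $(a,b)$ a \emph{candidate} if $e_{ab}\le z$, and notice that every jump of weight at most $z$ is a candidate.

\medskip\noindent\emph{An exploration.}
Fix integers $J$ and $R$. Let $A$ be the union of the paths to the root from $J$ independent uniform vertices. List the candidates leaving $A$, and add the paths from their targets. Then list the candidates leaving the new vertices, and continue for $R$ generations.

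The candidates are independent of $(p,u,\phi)$, and their targets are uniform. We may generate the targets in advance as an independent sequence. Lemma~\ref{L:subtree} then applies to any bounded number of them. The sources converge to a Poisson process on the explored branches, of rate $z/\sigma=3K/2$ per unit length. In particular the total number of paths explored is tight.

If $V_a\le U_b$, a candidate has weight $w(a,b)=e_{ab}$. If $V_a>e^zU_b$, its weight exceeds $z$, since $\Lambda'\le1$. Now $U_b$ is asymptotically uniform, and it is independent of the limiting geometry because Lemma~\ref{L:subtree} holds for arbitrary starting vertices. Moreover all long stretches are typical. By \eqref{h}, in the limit each candidate is independently a jump of weight at most $z$ with probability $2/3$. Its rescaled weight $w\sqrt{n/3}$ is then uniform on $[0,K]$.

The explored branches and jumps therefore converge to the result of the same exploration in $\mathcal T$, using the jumps of energy at most $K$. In the limit, no source coincides with another source or with a branch point, and no sum of energies equals $K$. Hence the assignments of excess at most $z$ that are contained in the explored structure converge to the corresponding excitations, with their rescaled excesses and lengths.

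\medskip\noindent\emph{Nothing is missed.}
The exploration finds every assignment of excess at most $z$ that has at most $R$ jumps and all of whose nontrivial cycles meet $A$. We show that other assignments of excess at most $z$ are unlikely to exist.

With high probability no candidate leaves $r$, so they all fix $r$. By part 1 of Lemma~\ref{L:moment} and \eqref{sumB}, with high probability none moves more than $n^{3/5}$ vertices. Among the rest, part 2 bounds the expected number with more than $R$ jumps by
\[ C\sum_{j>R}\frac{(\sqrt3K)^j}{j!\,(j-1)!}\int_0^\infty t^{j-1}e^{-ct^2}\,dt, \]
up to $o(1)$. This tends to zero as $R\to\infty$.

A single cycle is itself an assignment of no larger excess. So it remains to bound the number of such assignments that avoid $A$. Condition on $A$. By Lemma~\ref{L:subtree} we may assume that $|A|=O(\sqrt n)$, that $q(A)\ge c|A|/n$, and that $|A\cap H|\ge c|A|$.

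Adding paths disjoint from $A$ does not change the component of the root. By Lemma~\ref{L:forest}, their conditional probability is therefore $1+o(1)$ times the product of their transition probabilities. We can now repeat the proof of Lemma~\ref{L:moment}. By \eqref{doeblin}, the runs avoid $A$ with probability at most $e^{-cs|A|/n}$. Taking the geometric mean of this bound and the earlier one, the expected number of assignments avoiding $A$ is at most
\[ CK\int_0^\infty\exp\big(C\sqrt{Kt}-ct^2-ct\,\sigma|A|\big)\,dt+o(1). \]
Here $\sigma|A|$ converges to the total length of $J$ branches of $\mathcal T$, which tends to infinity in probability as $J\to\infty$. So this bound also tends to zero.

In $\mathcal T$ there are finitely many excitations of energy at most $K$. Each of their paths has a set of descendants of positive mass, so they too are all found once $J$ and $R$ are large. Letting $n\to\infty$, and then $J,R\to\infty$, we conclude that the rescaled pairs of excess and distance with first coordinate at most $K$ converge as a point process. Since $K$ is arbitrary, this proves Theorem~\ref{T:limit} for exponential costs.

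\subsection{Uniform costs}\label{S:uniform}

Replace every entry larger than $\log^3n$ by $\infty$. The resulting laws of an exponential entry of mean $n$ and of a uniform entry in $[0,n]$ have squared Hellinger distance $O(n^{-3}\log^9n)$. There are $n^2$ entries, so the two matrices can be coupled to have, with high probability, exactly the same entries below $\log^3n$.

In the exponential model, $u_a\le\max p+\log^2n$ for all $a$ except with reference probability $o(1/n)$. With high probability we thus have $u_a-p_b\le2\log^2n$ for all $a$ and $b$. An assignment that uses an entry above $\log^3n$ then has excess more than 1, whatever the values of these large entries. The two models therefore have the same assignments of excess at most 1, with the same costs. This completes the proof of Theorem~\ref{T:limit}. \qed

\section{Counting near-optimal assignments}\label{S:count}

In this section we prove Theorem~\ref{T:count}. In the rescaled costs, the bound on the excess is $z=n\epsilon$. We write
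\[ \lambda=n\epsilon^{2/3},\qquad\text{so that}\qquad z=\lambda^{3/2}/\sqrt n,\quad\lambda\to\infty,\quad\lambda\le n . \]

\subsection{The upper bound}

We have $2\sqrt{zs}\le cs^2/(2n)+C\lambda$. By \eqref{sumB} it follows that $\sum_{s,j}B(s,j)\le e^{C\lambda}$.

If $\lambda>\log^2n$, the upper bound follows from part 1 of Lemma~\ref{L:moment} and Markov's inequality.

If $\lambda\le\log^2n$, then $z\to0$, and with high probability no assignment of excess at most $z$ moves $r$. We use part 2 for $s\le n^{2/3}$. For larger $s$, part 1 gives a total of $o(1)$. Again Markov's inequality finishes the proof.

\subsection{Many disjoint paths with many entrances}

For the lower bound we find about $\lambda$ disjoint paths in the tree that can be linked cheaply in many ways. Fix a small absolute constant $\kappa$, and then a much smaller constant $c_0$. Let
\[ j=\lceil c_0\lambda\rceil,\qquad\ell=\big\lfloor\sqrt{\kappa n/j}\big\rfloor . \]
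Since $\lambda\le n$, the choice of $c_0$ makes $\ell$ larger than any constant we need.

A \emph{stick} is a path of $\phi$ with $2\ell$ vertices, such that at least $\ell/10$ vertices of its first half are in $H$, and at least $\ell/10$ vertices of its second half are open. Given a family of disjoint sticks, the \emph{head} of one of them is the set of vertices in $H$ whose path towards the root first meets the family in the first half of that stick.

\begin{Lemma}\label{L:sticks}
With high probability there is a family of disjoint sticks, chosen independently of the $e_{ab}$, in which at least $m=\lceil\kappa j/1000\rceil$ sticks have heads of size at least $\kappa n/(10^4j)$.
\end{Lemma}

\begin{proof}
We describe an exploration that succeeds with reference probability $1-e^{-cj}$ for regular $p$, where $c$ may depend on $\kappa$. We first check that this suffices.

If $\lambda>\log^2n$, it suffices by Proposition~\ref{P:law}. If $\lambda\le\log^2n$, we begin by revealing the path $A_0$ from a uniform vertex to the root, and we regard its vertices as already visited. By Lemma~\ref{L:subtree}, with high probability $A_0$ is typical, $|A_0|\le j\ell$, and $q(A_0)\ge1/(\lambda\sqrt n)$. The exploration visits $O(\sqrt{\lambda n})$ vertices. By Lemma~\ref{L:forest}, the actual conditional probability of any outcome is at most $O(\lambda^{3/2})$ times its reference probability. In both cases the failure probability tends to zero.

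\medskip\noindent\emph{First phase.}
Choose $j$ uniform starting points in $H$, one at a time. From each we follow $\phi$ for $2\ell$ vertices, stopping if we meet a vertex already visited. Over both phases at most $4j\ell$ vertices will be visited.

A free run of the chain from a uniform point of $H$ has law at most $Cq$ at every time. By \eqref{stationary}, it meets the earlier paths with probability $O(j\ell^2/n)=O(\kappa)$. By \eqref{upper} and rapid mixing, it meets itself with probability $O(\ell^2/n+\ell n^{-1}\log^4n)=O(\kappa)$. By \eqref{doeblin}, it has enough open vertices and enough vertices in $H$ with probability at least $9/10$.

Each attempt therefore gives a stick with conditional probability at least $3/4$. Except with probability $e^{-cj}$, we obtain at least $j/2$ sticks. These form our family.

\medskip\noindent\emph{Second phase.}
Choose $j$ further uniform points of $H$, and follow each until it meets a visited vertex, for at most $\ell$ steps. Call this a success if the vertex it meets is in the first half of a stick that has had no earlier success.

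As long as there have been fewer than $j/4$ successes, at least $j\ell/40$ vertices of $H$ would give a success. Each step is made with probability at least $1/2$, by the estimates above. By \eqref{doeblin}, it then succeeds with probability at least $j\ell/(80n)$. So each attempt succeeds with conditional probability at least $\kappa/200$. Except with probability $e^{-cj}$, there are at least $\kappa j/400$ successes, and their starting points lie in distinct heads.

\medskip
We now return to the actual model. The starting points of the second phase are independent of the heads. The heads of size less than $\kappa n/(10^4j)$ contain at most $\kappa n/10^4$ vertices in all. With high probability they contain at most $4\kappa j/10^4$ of the starting points. At least $m$ of the successes therefore belong to large heads.
\end{proof}

\subsection{Linking the paths}

Keep $m$ sticks with large heads. Draw an arrow from one of them to another if $e_{ab}\le M/\ell$ for some open vertex $a$ in the second half of the first and some $b$ in the head of the second. Here $M$ is a constant depending only on $\kappa$. Since $a$ is open and $b\in H$, we then have $w(a,b)\le M/\ell$.

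For two disjoint sets of at least $m/20$ sticks, the number of such pairs $(a,b)$ is at least $j\ell n$ times a constant depending on $\kappa$. If $M$ is large, the probability that there is no arrow from the first set to the second is at most $5^{-m}$. There are at most $4^m$ pairs of sets. With high probability there is thus an arrow from any such set to any other disjoint from it.

It follows that every set of $\lfloor m/2\rfloor$ sticks contains a directed cycle through at least $m/4$ of them. To see this we use the depth-first search argument of \cite{BKS12}. Search the set until the finished and the unvisited sticks are equally many. There is no arrow from the former to the latter, so each kind has fewer than $m/20$ members. The remaining sticks form a directed path. An arrow from one of its last $\lceil m/20\rceil$ sticks to one of its first $\lceil m/20\rceil$ closes the required cycle.

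A given cycle lies in at most $\binom{\lfloor3m/4\rfloor}{\lfloor m/4\rfloor}$ of the $\binom m{\lfloor m/2\rfloor}$ sets. For large $m$ we therefore get at least $2^{m/4}$ cycles with different sets of sticks.

Each of these cycles gives an assignment. We enter a head by a jump, follow $\phi$ into the stick and along it, and leave by the next jump. The parts belonging to different sticks are disjoint, by the definition of the heads. Different sets of sticks give different assignments. The excess is at most $mM/\ell$, which is at most $j^{3/2}/\sqrt n$ times a constant depending on $\kappa$. This is at most $z$ if $c_0$ is small enough.

Hence $N(\epsilon)\ge2^{m/4}$ with high probability, and the proof of Theorem~\ref{T:count} is complete. \qed

\section{Observations and conjectures}

For large $\xi$, the intensity \eqref{intensity} is concentrated near $t=\xi^{1/3}$. Its integral over $t$ is $\exp((3/2+o(1))\,\xi^{2/3})$. Thus both the exponent $2/3$ of Theorem~\ref{T:count} and the exponent 3 of Aldous and Percus are already visible in the limit of Theorem~\ref{T:limit}. Our proof does not give matching constants in Theorem~\ref{T:count}, and we expect the first moment to overestimate the typical count.

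\begin{Conjecture}
There is a constant $\gamma>0$ such that $\log N(\epsilon)/(n\epsilon^{2/3})\to\gamma$ in probability whenever $n^{-3/2}\ll\epsilon\ll1$.
\end{Conjecture}

Uniform spanning trees of many well-connected graphs are known to converge to the continuum random tree \cite{AS24,PR04}, and Lemma~\ref{L:subtree} is a result of that kind. What is special about bipartite matching is Proposition~\ref{P:law}, which turns the dual solution into a weighted spanning tree at all. We know of no counterpart for matching on the complete graph, where odd cycles enter. We expect the exponents to be the same there, but have not proved it.

Finally, our arguments say nothing about the complex zeros of the moment generating function of $C_n$. The conjectures of \cite{W26} on the zero-free disk and on positivity of the cumulants are not settled here.

\end{document}
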